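\documentclass{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\CR}{\mathbf R}
\newcommand{\CS}{\mathbf S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Extinction of the Brownian Fleming--Viot system]{Extinction of the Brownian Fleming--Viot particle system in a bounded domain}
\author{Claude}
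\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ Brownian particles in a bounded domain of $\R^d$. A particle which reaches the boundary jumps to the position of another one, chosen uniformly. Burdzy asked whether the jumps can accumulate in finite time. This is known to be impossible for $N=2$. We prove that it is possible for every $N\geq3$ and every $d\geq2$. The domain is a ball with disjoint spherical holes accumulating at its center, and it does not depend on $N$. Extinction is almost sure from every initial configuration, and its time has a uniform exponential tail. The proof combines a global Doeblin estimate for a set of nearly coincident configurations with a Lyapunov function whose drift is explicit and proportional to $N-2$.
\end{abstract}

\maketitle

\section{Introduction}
This article settles the non-extinction problem for the particle system introduced in \cite{BHIM96,BHM00}. We show that in some bounded domains, the system ceases to be defined after a finite time as soon as it has three particles or more.

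\subsection{Description of the model}
Let $D\subset\R^d$ be a bounded domain (a connected open set) and let $N\geq2$. The process $X_t=(X^1_t,\dots,X^N_t)$ starts from a configuration $x\in D^N$. Between jumps, its coordinates move as independent standard Brownian motions $B^1,\dots,B^N$. When particle $i$ reaches $\partial D$, an index $j\neq i$ is drawn uniformly and particle $i$ restarts from the position of particle $j$. Almost surely, two particles never reach the boundary together. This defines a c\`adl\`ag strong Markov process with jump times $T_1<T_2<\cdots$, up to the time
\[
T_\infty:=\lim_{l\to\infty}T_l .
\]
The system is said to become \emph{extinct} when $T_\infty<\infty$. The following question is on Burdzy's list of open problems \cite{Bur}.
\begin{quote}
Does $T_\infty=\infty$ hold almost surely in every bounded domain?
\end{quote}

\subsection{Probabilistic background}
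The system is a standard way to simulate a process conditioned on survival, and to approximate the ground state of the Dirichlet Laplacian \cite{BHM00,Vil14}. These uses require that the jumps do not accumulate. A positive answer for all domains was stated in \cite[theorem~1.1]{BHM00}, but the proof contains an error, as explained in \cite{BBF12}.

Non-extinction was later established under regularity conditions on the boundary \cite{Lob09,BBF12,GK12,Vil14}. In particular, Bieniek, Burdzy and Finch \cite{BBF12} treat Lipschitz domains whose Lipschitz constant is below a threshold depending on $N$ and $d$. Kwa\'snicki \cite{Kwa24} removed all regularity conditions for $N=2$, by exhibiting an invariant measure for the chain observed at the jump times.

In the other direction, Bieniek, Burdzy and Pal \cite{BBP12} obtained extinction when the Brownian motions are replaced by diffusions with a singular drift towards the boundary. For Brownian particles with $N\geq3$, we know of neither a proof nor a counterexample prior to this work.

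\subsection{Perspectives}
Our domain has infinitely many holes. We do not know whether extinction can occur in a simply connected planar domain, or in a Lipschitz domain with a large constant. Both questions seem to require an analogue of theorem~\ref{th:corrector} for a channel with absorbing walls.

\subsection{Goal of the paper}
We build a domain in which the jumps themselves carry the particles to one boundary point.

Our use of a global Doeblin estimate follows the study by Veltz \cite{Vel25} of a neuron with an explosive flow. There, spikes are triggered by an unbounded jump rate instead of a threshold, and the process is observed on its reset line. A global Doeblin estimate for this enclosed chain is obtained by prescribing finitely many successive jumps. A Lyapunov function controls the chain, and the continuous time process is recovered from the chain and its holding times.

Here, the analogue of the reset line is a neighborhood of the diagonal of $D^N$, and $N-1$ prescribed jumps lead to it. We also work first with an unbounded jump rate, in place of the boundary. The conclusion is opposite to that of \cite{Vel25}: the Lyapunov function shows that our enclosed chain is transient, with summable holding times.

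The new ingredient is the source of this transience. When the killing rate is large, the particles form a small cloud. We show that in a periodic and asymmetric killing rate, the cloud has a nonzero drift when $N\geq3$, although each particle is reversible. This is a ratchet effect in the sense of \cite{Rei02}. By shrinking the period as one approaches the origin, we make the cloud cross infinitely many periods in finite time.

Three classical tools are used. The cohesion of a resampled population goes back to Moran \cite{Mor75} and Kingman \cite{Kin76}. The drift is computed with perturbed test functions \cite{PSV77}. Finally, a killing rate can be imitated by many small holes \cite{Kac74,RT75,PV80,CM82}. We prove the versions that we need.

\subsection{Plan of the paper}
Sections~\ref{s:notations} and~\ref{s:main} contain the notations and the results. The drift in a periodic rate is computed in section~\ref{s:periodic}. It is applied to a radial rate in section~\ref{s:soft}, and this rate is replaced by holes in section~\ref{s:holes}. Section~\ref{s:doeblin} contains the Doeblin estimate and the proof of extinction. A consequence is drawn in section~\ref{s:applications}. The appendix deals with small holes.

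\section{Notations and assumptions}\label{s:notations}
We fix $d\geq2$ and write $n:=N-1$ and $r_k:=2^{-k}$. For a configuration $x$, we set $\diam(x):=\max_{i,j}|x_i-x_j|$. Constants may depend on $d$, on $N$ and on the function $U$ below, unless stated otherwise.

\subsection{Deterministic part}
The construction depends on a periodic profile.

\begin{assumption}\label{as:U}
The function $U:\R\to(0,\infty)$ is smooth, $2\pi$-periodic, and
\[
I:=\int_0^{2\pi}\frac{U'(s)^3}{U(s)^4}\,ds>0 .
\]
\end{assumption}

An example is $U(s)=(2+\sin s-\frac12\sin 2s)^{-3}$. Indeed, in this case $U'^3/U^4=-27(\cos s-\cos2s)^3$ and $I=81\pi/2$.

We define on $\R^d\setminus\{0\}$ the killing rate
\begin{equation}\label{eq:V}
V(y):=|y|^{-14}\,U(\theta(|y|)),\qquad \theta(r):=\frac{r^{-5}}5 .
\end{equation}
At distance $r$ from the origin, a particle killed at rate $V$ lives for a time of order $r^{14}$ and travels a distance of order $r^7$, while the period of $V$ is of order $r^6$.

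Let $G$ be the fundamental solution of $-\frac12\Delta$. Thus $G(\varrho)=\pi^{-1}\log(1/\varrho)$ if $d=2$, and $G(\varrho)$ is a positive multiple of $\varrho^{2-d}$ if $d\geq3$. We also write $G(y)$ for $G(|y|)$.

\begin{definition}[Holes and cores]\label{def:holes}
Let $Q$ be a closed cube with center $z_Q$ and side $a_Q$. Let $W\geq0$ be bounded on $Q$ and set $\mu_Q:=\int_QW$. The hole of $Q$ for $W$ is the closed ball with center $z_Q$ and radius $\varrho_Q$ given by $\mu_QG(\varrho_Q)=1$; there is no hole if $\mu_Q=0$. The core of $Q$ is the open ball with center $z_Q$ and radius $a_Q^{1+1/d}$.
\end{definition}

If $a_Q$ is small enough in terms of $\sup_QW$, then
\begin{equation}\label{eq:small}
\varrho_Q<a_Q^{1+1/d}<a_Q/4 .
\end{equation}

\begin{definition}[Domain]\label{def:D}
For $k\geq0$, divide the layer $L_k:=\{r_{k+1}\leq\|y\|_\infty\leq r_k\}$ into dyadic cubes of side $a_k\leq r_{k+1}$, small enough for \eqref{eq:small} to hold with $W=V$. Taking the holes for $V$ and the cores of all these cubes, we set
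\[
D:=\{0<|y|<2d\}\setminus\bigcup\text{holes},\qquad
D_0:=\{0<|y|\leq2d-1\}\setminus\bigcup\text{cores}.
\]
We also set $L_{-1}:=\{\|y\|_\infty\geq1\}$.
\end{definition}

The holes are disjoint closed balls which accumulate only at $0$. Hence $D$ is a bounded domain, and its boundary is smooth except at the origin. The set $D_0$ is contained in $D$ and contains the faces of all the cubes.

\begin{definition}[Reset set]
We set
\[
\CR:=\{x\in(\R^d)^N: x_1\neq0,\ \diam(x)\leq|x_1|^{6.9}\},\qquad
\CR_k:=\{x\in\CR: r_{k+1}\leq|x_1|\leq r_k\}.
\]
For $k\geq3$, the coordinates of any $x\in\CR_k$ lie in the annulus $A_k:=\{r_k/4<|y|<2r_k\}$.
\end{definition}

\subsection{Stochastic part}
We write $\P^D_x$ for the law of the system in $D$. We write $\P^W_x$ for the law of the system with \emph{soft killing}: there is no boundary, and particle $i$ jumps at rate $W(X^i_t)$ to the position of a uniformly chosen other particle. For a single Brownian motion $B$ started from $y$ we write $\P_y$, and $\tau$ is its exit time from $D$.

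On the real line and with the rate $\eps^{-2}U$, the system with soft killing has generator
\[
\cL_\eps:=\cD+\eps^{-2}\cJ,\qquad \cD:=\frac12\sum_i\partial_i^2,\qquad
\cJ f(s):=\frac1n\sum_{i\neq j}U(s_i)\bigl(f(s^{i\to j})-f(s)\bigr),
\]
where $s^{i\to j}$ is $s\in\R^N$ with $s_i$ replaced by $s_j$. We write $\ell:=\max_{i,j}|s_i-s_j|$. A function on $\R^N$ is called \emph{periodic} if it is unchanged when $2\pi$ is added to all the coordinates simultaneously.

The next event describes one successful step of the enclosed chain. The constants $\kappa,\gamma\in(0,1)$ depend on $N$ and are fixed in proposition~\ref{prop:soft}.

\begin{definition}\label{def:E}
Let $t_k:=\kappa r_k^5$. The event $\cE_k$ occurs when $t_k<T_\infty$, all the particles stay in a compact subset of $A_k$ during $[0,t_k]$, and
\[
|X^1_{t_k}|<\gamma|X^1_0|,\qquad \diam(X_{t_k})<|X^1_{t_k}|^{6.9}.
\]
\end{definition}

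\section{Main results}\label{s:main}
We start with the answer to the question of the introduction.

\begin{theorem}\label{th:main}
Grant assumption~\ref{as:U} and let $d\geq2$. There is a positive sequence $(a_k^*)_{k\geq0}$ such that the following holds for the domain $D$ of definition~\ref{def:D} whenever $a_k\leq a_k^*$ for all $k$. For every $N\geq3$, there are $C,c>0$ such that
\[
\forall x\in D^N,\ \forall t\geq0,\qquad \P^D_x(T_\infty>t)\leq Ce^{-ct}.
\]
In particular, the system becomes extinct almost surely, for every $N\geq3$ and every initial configuration.
\end{theorem}

The same domain serves for all $N\geq3$, whereas two particles never become extinct in it \cite{Kwa24}. The difference between the two cases is visible in the next result, which provides the Lyapunov function.

\begin{theorem}\label{th:corrector}
Grant assumption~\ref{as:U} and let $N\geq3$. Let $\bar H$ be the mean of $U^{n}$ over a period and
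\[
c_N:=\frac{(N-1)^2(N-2)}{16}\,\frac{I}{\int_0^{2\pi}U^{-n}} .
\]
There are smooth functions $F_0,F_1$ on $\R^N$, with $F_0-\bar Hs_1$ and $F_1$ periodic, such that for $\eps\in(0,1]$ and $\ell\leq1$,
\begin{equation}\label{eq:corrector}
\bigl|\cL_\eps(F_0+\eps^2F_1)-c_N\eps^2\bigr|\leq C\bigl(\eps^{-2}\ell^5+\ell^3+\eps^2\ell\bigr).
\end{equation}
\end{theorem}

The cloud has a size $\ell$ of order $\eps$, and for such configurations the right hand side is $O(\eps^3)$. This drift already produces extinction for the explicit rate \eqref{eq:V}.

\begin{theorem}\label{th:soft}
Grant assumption~\ref{as:U} and let $N\geq3$. There is $C>0$ such that $\P^V_x(T_\infty\leq1)\geq1-C|x_1|$ for all $x\in\CR$.
\end{theorem}

\section{Preliminary results on the periodic generator}\label{s:periodic}
In this section, $N\geq3$, $\eps\leq1$ and $\ell\leq1$. We write $p:=U'/U$ and $U_i:=U(s_i)$, and similarly for other functions of one variable. When such a function has neither index nor argument in an identity on $\R^N$, it is evaluated at $\bar s:=N^{-1}\sum s_i$.

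For a function $g$ of $k\leq N$ variables, $[g]$ denotes the average of $g(s_{i_1},\dots,s_{i_k})$ over all $k$-tuples of distinct indices. Clearly $\cD[g]=[\frac12\Delta g]$. A particle of the tuple jumps either to one of the $k-1$ other particles of the tuple, or to one of the $N-k$ remaining ones. For symmetric $g$, this gives
\begin{equation}\label{eq:J}
\cJ[g]=-[(U_1+\dots+U_k)g]+\frac{k(k-1)}n\,[U_k\,g(s_1,s_1,s_2,\dots,s_{k-1})]+\frac{k(N-k)}n\,[U_{k+1}g].
\end{equation}
The second term is absent when $k=1$ and the third when $k=N$.

We use the following coordinates. For a pair, $u:=s_1-s_2$ and $m:=(s_1+s_2)/2$. For a triple, $c:=(s_1+s_2+s_3)/3$, $y_i:=s_i-c$ and $\sigma_j:=y_1^j+y_2^j+y_3^j$. Since $\sigma_1=0$, one has $\sigma_4=\sigma_2^2/2$ and $u^2=2\sigma_2-3y_3^2$. We set
\[
M_2:=[u^2],\qquad M_4:=[u^4],\qquad M_{22}:=[u^2(s_3-s_4)^2],\qquad M_{31}:=[(s_4-c)\sigma_3],
\]
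the last two being used only when $N\geq4$. Then
\begin{equation}\label{eq:poly}
[u^2(s_1-s_3)^2]=\tfrac12M_4,\qquad[\sigma_2^2]=\tfrac23M_4,\qquad M_{31}=\tfrac13M_{22}-\tfrac19M_4 .
\end{equation}
The first two identities follow from $\alpha^4+\beta^4+\delta^4=\frac12(\alpha^2+\beta^2+\delta^2)^2$ for $\alpha+\beta+\delta=0$, applied to the three differences of a triple. It is enough to check the last one for $N=4$. The symmetric and translation invariant quartic forms then make a space of dimension two, and $(M_4,M_{22},M_{31})$ equals $(\frac12,0,-\frac1{18})$ at $(1,0,0,0)$ and $(\frac23,\frac23,\frac4{27})$ at $(1,1,0,0)$.

The first lemma removes the leading effect of the jumps on $[h]$.

\begin{lemma}\label{lem:pair}
Let $h$ be smooth with $2\pi$-periodic derivative, and define the periodic function
\[
g:=-\frac n2\,\frac{U_1-U_2}{U_1+U_2}\,(h_1-h_2).
\]
Then
\begin{equation}\label{eq:pair}
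\cL_\eps([h]+[g])=\Bigl[\tfrac14(h_1''+h_2'')+\bigl(\partial_u^2+\tfrac14\partial_m^2\bigr)g\Bigr]+\eps^{-2}\,\frac{n-1}n\,[(2U_3-U_1-U_2)g].
\end{equation}
Moreover $g=g_2(m)u^2+g_4(m)u^4+O(u^6)$, with
\begin{equation}\label{eq:g}
g_2=-\frac n4\,ph',\qquad g_4=-\frac n{96}\bigl((p''-2p^3)h'+ph'''\bigr).
\end{equation}
In particular,
\begin{equation}\label{eq:leading}
\cL_\eps([h]+[g])=\tfrac12U^n(U^{-n}h')'+O(\ell+\eps^{-2}\ell^3).
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:J}, $\cJ[h]=-\frac12[(U_1-U_2)(h_1-h_2)]$. As $g$ is symmetric and vanishes on the diagonal,
\[
\cJ[g]=-\frac1n[(U_1+U_2)g]+\frac{n-1}n[(2U_3-U_1-U_2)g].
\]
The first term equals $-\cJ[h]$, which proves \eqref{eq:pair}. For \eqref{eq:g}, we multiply the two expansions at $m$
\begin{gather*}
\frac{U_1-U_2}{U_1+U_2}=\tanh\frac{\log U_1-\log U_2}2=\frac p2u+\frac{p''-2p^3}{48}u^3+O(u^5),\\
h_1-h_2=h'u+\frac{h'''}{24}u^3+O(u^5).
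\end{gather*}
Finally, $\frac12h''+2g_2=\frac12U^n(U^{-n}h')'$, which gives \eqref{eq:leading}.
\end{proof}

Let $E:=\eps^{-2}\ell^5+\ell^3+\eps^2\ell$. We write $\Psi\sim\Psi'$ when
\[
\Psi-\Psi'=\cL_\eps(\Theta_0+\eps^2\Theta_1)+O(E)
\]
for some smooth periodic functions $\Theta_0,\Theta_1$ on $\R^N$ which do not depend on $\eps$.

\begin{lemma}\label{lem:average}
For every smooth $2\pi$-periodic function $\psi$,
\[
\psi M_2\sim n\eps^2\frac\psi U,\qquad
\eps^{-2}\psi M_4\sim6n^2\eps^2\frac\psi{U^2},\qquad
\eps^{-2}\psi M_{31}\sim\frac{n^2}9\eps^2\frac\psi{U^2},\qquad
\eps^2\psi\sim\eps^2\,\frac{\int_0^{2\pi}\psi U^{-n}}{\int_0^{2\pi}U^{-n}} .
\]
\end{lemma}
\begin{proof}
Let $\cJ_0$ be the operator $\cJ$ for $U\equiv1$. If $M$ is a translation invariant homogeneous polynomial of degree $j\geq2$, then
\[
\cL_\eps(\psi M)=\psi\,\cD M+\eps^{-2}U\psi\,\cJ_0M+O(\ell^{j-1}+\eps^{-2}\ell^{j+1}).
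\]
From \eqref{eq:J} and \eqref{eq:poly},
\begin{gather*}
\cD M_2=2,\qquad \cD M_4=12M_2,\qquad \cD M_{22}=4M_2,\\
\cJ_0M_2=-\tfrac2nM_2,\qquad\cJ_0M_4=-\tfrac2nM_4,\qquad\cJ_0M_{22}=\tfrac1n(4M_4-12M_{22}).
\end{gather*}
The test function $\eps^2\frac{n\psi}{2U}M_2$ gives the first relation. The test function $\frac{n\psi}{2U}M_4$ gives $\eps^{-2}\psi M_4\sim6n\frac\psi UM_2$, hence the second one. The test function $\frac{n\psi}{12U}M_{22}$ gives
\[
\eps^{-2}\psi M_{22}\sim\frac n3\,\frac\psi UM_2+\frac13\eps^{-2}\psi M_4\sim\frac73n^2\eps^2\frac\psi{U^2}.
\]
The third relation follows from \eqref{eq:poly}, since $\frac79-\frac69=\frac19$.

For the last one, we may assume that $\int_0^{2\pi}\psi U^{-n}=0$. The equation $\frac12U^n(U^{-n}h')'=\psi$ then has a periodic solution $h$, the constant of integration being chosen so that $h'$ has mean zero. We conclude by multiplying \eqref{eq:leading} by $\eps^2$.
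\end{proof}

\begin{proof}[Proof of theorem~\ref{th:corrector}]
We take $h$ with $h'=U^n$, so that $[h]-\bar Hs_1$ is periodic, and $g$ as in lemma~\ref{lem:pair}.

\textbf{Step 1.} We expand \eqref{eq:pair}. Here $g_2=-h''/4$, so the first bracket is
\[
\Bigl[\tfrac12h''(m)+2g_2(m)+\bigl(\tfrac1{16}h''''+\tfrac14g_2''+12g_4\bigr)(m)\,u^2\Bigr]+O(\ell^4)=12g_4M_2+O(\ell^3),
\]
where by \eqref{eq:g}
\[
12g_4=-\frac n8\,U^n\bigl(p''+npp'+(n^2-2)p^3\bigr).
\]
For the second bracket, we expand at the center $c$ of the triple:
\begin{gather*}
2U_3-U_1-U_2=3U'(c)y_3+\tfrac12U''(c)(3y_3^2-\sigma_2)+O(\ell^3),\\
g=\bigl(g_2(c)-\tfrac12g_2'(c)y_3\bigr)u^2+O(\ell^4).
\end{gather*}
The averages of $u^2$, $y_3u^2$ and $y_3^2u^2$ over the permutations of the triple are $\sigma_2$, $-\sigma_3$ and $\sigma_2^2/6$. With $\phi:=U'g_2=-\frac n4p^2U^{n+1}$, we obtain
\begin{align*}
[(2U_3-U_1-U_2)g]&=\bigl[-3\phi(c)\sigma_3-\tfrac14\phi'(c)\sigma_2^2\bigr]+O(\ell^5)\\
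&=-3[\phi(c)\sigma_3]-\tfrac16\phi'M_4+O(\ell^5).
\end{align*}

\textbf{Step 2.} We cancel the cubic term. Let $q:=b(c)\sigma_3$ with
\[
b:=-\frac{n-1}2\,\frac\phi U=\frac{n(n-1)}8\,p^2U^n .
\]
As $\sigma_3$ is harmonic and translation invariant, $\cD[q]=O(\ell^3)$. Next,
\[
q(s_1,s_1,s_2)=-\tfrac29\,b(m+u/6)\,u^3 .
\]
The part of this expression which is odd in $u$ does not contribute to $[U_3\,q(s_1,s_1,s_2)]$, and the even part is $-\frac1{27}b'(m)u^4+O(u^6)$. Also, $U_1+U_2+U_3=3U(c)+O(\ell^2)$ and $U_4=U(c)+U'(c)(s_4-c)+O(\ell^2)$. Hence \eqref{eq:J} yields
\[
\cJ[q]=-\frac6n[(Ub)(c)\sigma_3]-\frac2{9n}Ub'M_4+\frac{3(n-2)}nU'b\,M_{31}+O(\ell^5),
\]
without the $M_{31}$ term when $N=3$. By the choice of $b$, the function $f:=[h]+[g]+[q]$ satisfies
\[
\cL_\eps f=12g_4M_2+\eps^{-2}\Bigl(-\frac{n-1}{6n}\phi'M_4-\frac2{9n}Ub'M_4+\frac{3(n-2)}nU'b\,M_{31}\Bigr)+O(E).
\]
Lemma~\ref{lem:average} gives $\cL_\eps f\sim\eps^2\Phi$, where
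\begin{equation}\label{eq:Phi}
\Phi:=\frac{12n\,g_4}U-\frac{n(n-1)\phi'}{U^2}-\frac{4n\,b'}{3U}+\frac{n(n-2)\,pb}{3U}.
\end{equation}

\textbf{Step 3.} We integrate $\Phi U^{-n}$ over a period. Note that $I=\int p^3/U$. Integrations by parts give
\begin{gather*}
\int\frac{p''}U=\int\frac{pp'}U=\frac I2,\qquad
\int\phi'U^{-n-2}=-\frac{n(n+2)}4I,\\
\int b'U^{-n-1}=(n+1)\int pb\,U^{-n-1}=\frac{(n+1)n(n-1)}8I.
\end{gather*}
The four terms of \eqref{eq:Phi} thus contribute, in this order,
\[
\int_0^{2\pi}\Phi U^{-n}=n^2(n-1)\,I\Bigl(-\frac{2n+3}{16}+\frac{n+2}4-\frac{n+1}6+\frac{n-2}{24}\Bigr)=\frac{n^2(n-1)}{16}\,I .
\]
By the last relation of lemma~\ref{lem:average}, $\cL_\eps f\sim c_N\eps^2$. This is \eqref{eq:corrector}, with $F_0=f-\Theta_0$ and $F_1=-\Theta_1$.
\end{proof}

\section{Study of the process with soft killing}\label{s:soft}
To use \eqref{eq:corrector}, we need the cloud to remain small for a long time.

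\begin{lemma}\label{lem:diam}
Let $0<\lambda_-\leq\lambda_+$ and assume that $\lambda_-r^{-14}\leq W\leq\lambda_+r^{-14}$ on $\R^d$. For $r$ small enough and any $x$, the following holds with $\P^W_x$-probability at least $1-r$:
\[
\diam(X_t)\leq\diam(x)+8r^{6.97}\ \text{ for }t\leq r^5,\qquad
\diam(X_t)\leq8r^{6.97}\ \text{ for }r^{13.99}\leq t\leq r^5 .
\]
\end{lemma}
\begin{proof}
We construct the jumps by thinning. Each ordered pair $(i,j)$ of distinct indices has a Poisson clock of rate $\lambda_+r^{-14}/n$, whose rings carry independent uniform marks in $[0,1]$. At a ring, particle $i$ jumps to particle $j$ if the mark is at most $r^{14}W(X^i_{t-})/\lambda_+$. A ring with mark at most $\lambda_-/\lambda_+$ always produces a jump; we call it sure.

Cut time into windows of length $r^{13.99}$, and each window into slots of length $r^{14}$. A window is good if the three following conditions hold.
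\begin{enumerate}
\item In one of its slots, the only rings are one sure ring for each of the pairs $(2,1),\dots,(N,1)$.
\item It contains at most $r^{-0.02}$ rings.
\item Each driving Brownian motion oscillates by at most $r^{6.99}$ in it.
\end{enumerate}
The slots are independent, and each has the property in (1) with a positive probability which does not depend on $r$. Together with Poisson and Gaussian tail bounds, this shows that a window is bad with probability smaller than any power of $r$. At most $r^{-9}$ windows meet $[0,r^5]$, so all of them are good with probability at least $1-r$.

Follow a particle backward in time, switching to the target at each of the jumps met along the way. This ancestral line is continuous. Within a good window, it consists of at most $r^{-0.02}+1$ pieces of the driving motions, so it oscillates by at most $2r^{6.97}$. This proves the first bound in the first window. At any later time, all the ancestral lines merge during the previous window, by (1). Since then, each has moved by at most $4r^{6.97}$, which proves the remaining claims.
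\end{proof}

\begin{proposition}\label{prop:soft}
Grant assumption~\ref{as:U} and let $N\geq3$. There are $\kappa,\gamma\in(0,1)$ and $C_N>0$ such that
\[
\forall k\geq3,\ \forall x\in\CR_k,\qquad\P^V_x(\cE_k)\geq1-C_Nr_k .
\]
\end{proposition}
\begin{proof}
Write $r=r_k$. By enlarging $C_N$, we may assume that $r$ is small. The probability of $\cE_k$ depends only on the rate inside $A_k$. We modify the rate outside so that lemma~\ref{lem:diam} applies, with $\lambda_\pm$ independent of $k$.

Let $\sigma$ be the first time at which $\diam(X_t)>2r^{6.9}$ or $|X_t^1|/|x_1|\notin[\frac34,\frac54]$. Jumps do not increase the diameter. Up to and including time $\sigma$, the particles therefore stay in a compact subset of $A_k$, and the phases $S^i:=\theta(|X^i|)$ satisfy $\ell=O(r^{0.9})$.

\textbf{Step 1.} We compute the drift. Write $\rho_i=|x_i|$ and $s_i=\theta(\rho_i)$ for a generic configuration. Since $\theta'(\rho)=-\rho^{-6}$, the generator acts on functions of the phases by
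\[
\mathcal Af=\sum_i\rho_i^{-12}\Bigl(\frac12\partial_i^2f+\frac{7-d}2\rho_i^5\,\partial_if\Bigr)+\frac1n\sum_{i\neq j}\rho_i^{-14}U(s_i)\bigl(f(s^{i\to j})-f(s)\bigr).
\]
We take $f:=F_0+\rho_1^2F_1$, where $\rho_1=(5s_1)^{-1/5}$. On $\{\ell\leq1\}$, periodicity shows that $F_0-\bar Hs_1$ and $F_1$ are bounded, and so are the first two derivatives of $F_0$ and $F_1$. Before $\sigma$, we have $\rho_i/\rho_1=1+O(r^5)$, and the first two derivatives and the jumps of $\rho_1^2$, as a function of $s_1$, are $O(r^7)$. Therefore
\[
\rho_1^{12}\mathcal Af=\cL_\eps(F_0+\eps^2F_1)\big|_{\eps=\rho_1}+O(r^3)=c_N\rho_1^2+O(r^{2.5}),
\]
by theorem~\ref{th:corrector}. As $c_N>0$, there are $c_1,c_2>0$ such that $c_1r^{-10}\leq\mathcal Af\leq c_2r^{-10}$ before $\sigma$.

\textbf{Step 2.} We bound the fluctuations. The process
\[
\mathcal M_t:=f(S_{t\wedge\sigma})-f(S_0)-\int_0^{t\wedge\sigma}\mathcal Af(S_v)\,dv
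\]
is a martingale. The gradient and the jumps of $f$ are bounded, so $\E\mathcal M_t^2\leq Cr^{-14}t$. By Doob's inequality, for a fixed $\kappa\in(0,1)$,
\[
\P\Bigl(\sup_{t\leq t_k}|\mathcal M_t|>\tfrac12c_1\kappa r^{-5}\Bigr)\leq C_\kappa\,\frac{r^{-9}}{r^{-10}}=C_\kappa r .
\]

\textbf{Step 3.} We work outside this event and the exceptional event of lemma~\ref{lem:diam}. For $t\leq t_k\wedge\sigma$,
\[
c_1r^{-10}t-\tfrac12c_1\kappa r^{-5}-C\leq\bar H\,(S^1_t-S^1_0)\leq(c_1+c_2)\kappa r^{-5}+C.
\]
Recall that $S^1_0\in[r^{-5}/5,32r^{-5}/5]$. We fix $\kappa$ so small that, for small $r$, these bounds force $|X^1_t|/|x_1|\in[0.9,1.1]$. Lemma~\ref{lem:diam} gives $\diam(X_t)<2r^{6.9}$, so $\sigma>t_k$.

At time $t_k$, the lower bound yields $S^1_{t_k}-S^1_0\geq c_1\kappa r^{-5}/(4\bar H)$. Hence $|X^1_{t_k}|<\gamma|x_1|$ for some $\gamma<1$ independent of $k$. Finally, $\diam(X_{t_k})\leq8r^{6.97}<|X^1_{t_k}|^{6.9}$, and $\cE_k$ occurs.
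\end{proof}

\begin{proof}[Proof of theorem~\ref{th:soft}]
We may assume that $|x_1|$ is small. We define the enclosed chain $(\mathbf x_l,\mathbf t_l)$ as follows, starting from $(x,0)$. Given $\mathbf x_l\in\CR$, let $k$ be such that the norm of its first coordinate lies in $(r_{k+1},r_k]$. If the process restarted at time $\mathbf t_l$ realizes $\cE_k$, we set $\mathbf t_{l+1}:=\mathbf t_l+t_k$ and $\mathbf x_{l+1}:=X_{\mathbf t_{l+1}}\in\CR$. Otherwise the chain stops.

At step $l$ we have $r_k\leq2\gamma^l|x_1|$. By the Markov property and proposition~\ref{prop:soft}, the chain stops with probability at most $2C_N|x_1|/(1-\gamma)$. If it never stops, then
\[
\mathbf t_\infty:=\lim_l\mathbf t_l\leq\sum_{l\geq0}(2\gamma^l|x_1|)^5\leq1,
\]
and all the particles converge to $0$ as $t\uparrow\mathbf t_\infty$. A Brownian motion does not hit $0$, so almost surely this requires infinitely many jumps. Thus $T_\infty\leq1$.
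\end{proof}

\section{Study of the process with holes}\label{s:holes}
We now choose the mesh sizes so that the estimates for the rate $V$ carry over to $D$. Let $t_k':=(4\sqrt d\,r_k)^{14}$.

\begin{proposition}\label{prop:holes}
Grant assumption~\ref{as:U}. There are $\alpha>0$, $k_1\geq3$ and a positive sequence $(a^*_k)$, all independent of $N$, such that the following holds when $a_k\leq a_k^*$ for all $k$.
\begin{enumerate}
\item If $3\leq N\leq k$ and $x\in\CR_k\cap D_0^N$, then
\[
\P^D_x\bigl(\cE_k,\ X_{t_k}\in D_0^N\bigr)\geq1-(C_N+1)r_k .
\]
\item If $k\geq k_1$, $y\in D$ and $r_{k+1}\leq|y|\leq r_k$, then $\P_y(\tau\leq r_k^{14})\geq\alpha$.
\item If in addition $y\in D_0$, then
\[
\P_y\Bigl(\tau>t'_k,\ \sup_{t\leq t_k'}|B_t-y|<r_k^{6.95},\ B_{t_k'}\in D_0\Bigr)\geq\alpha .
\]
\end{enumerate}
\end{proposition}
\begin{proof}
For $k\geq3$, let $W_k\geq0$ be a smooth function, supported in $\{r_k/16<|y|<8r_k\}$ and equal to $V$ on $\{r_k/8\leq|y|\leq4r_k\}$. Consider the cubes of definition~\ref{def:D} which meet the support of $W_k$, and their holes for $W_k$. When these cubes are small, those which meet $A_k$ have the same holes for $W_k$ and for $V$. As long as the particles stay in $A_k$, we may thus replace $D$ by the complement of the holes for $W_k$, to which the appendix applies. We show that each estimate at index $k$ holds once these cubes are small enough.

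\textbf{Point (1).} Fix $N$ and $k$. If the claim fails, there are meshes tending to $0$ and configurations $x^{(m)}\in\CR_k$, with coordinates outside the cores, which violate it. By compactness, we may assume that $x^{(m)}\to x\in\CR_k$. The event $\cE_k$ is open for the Skorokhod topology on $[0,t_k]$. By lemma~\ref{lem:system}, the lower limit of the probabilities in (1) is at least $\P^{W_k}_x(\cE_k)=\P^V_x(\cE_k)\geq1-C_Nr_k$. This is a contradiction.

\textbf{Points (2) and (3).} On $A_k$, the rate $V$ lies between two fixed positive multiples of $r_k^{-14}$. Also, the probability that $B$ moves by $r_k^{6.95}$ before time $t_k'$ tends to $0$ as $k\to\infty$. Let $\zeta$ be the killing time of $B$ at rate $W_k$. There are therefore $\al                                                pha>0$ and $k_1$ such that, for $k\geq k_1$ and $r_{k+1}\leq|y|\leq r_k$,
\[
\P_y(\zeta\leq r_k^{14})\geq3\alpha,\qquad
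\P_y\Bigl(\zeta>t_k',\ \sup_{t\leq t'_k}|B_t-y|<r_k^{6.95}\Bigr)\geq3\alpha,
\]
and $B$ leaves $A_k$ before time $r_k^{14}$ with probability at most $\alpha$. Point (2) follows from \eqref{eq:semigroup} with $f=1$, since $w\leq1+o(1)$ there. Point (3) follows by the compactness argument above, from \eqref{eq:single} and \eqref{eq:cores}.

For each $k$, we have imposed finitely many conditions on the layers which meet the support of $W_k$. Each layer meets finitely many of these supports, so a positive $a_k^*$ can be chosen for each layer.
\end{proof}

From now on, $D$ is as in proposition~\ref{prop:holes} and $N\geq3$ is fixed.

\begin{corollary}\label{cor:chain}
There is $r_*>0$ such that $\P^D_x(T_\infty\leq1)\geq\frac12$ for all $x$ in
\[
\CR_*:=\{x\in\CR\cap D_0^N:|x_1|\leq r_*\}.
\]
\end{corollary}
\begin{proof}
We run the enclosed chain from the proof of theorem~\ref{th:soft}, and we also stop it when it leaves $D_0^N$. If $r_*\leq2^{-N}$, then point (1) of proposition~\ref{prop:holes} applies at each step. For $r_*$ small enough, the chain never stops with probability at least $\frac12$. In this case, all the particles converge to $0\notin D$ at a time $\mathbf t_\infty\leq1$. At any time before $T_\infty$, at least $N-1$ particles have their left limit in $D$. Hence $T_\infty\leq\mathbf t_\infty$.
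\end{proof}

\section{Doeblin estimate and extinction}\label{s:doeblin}
It remains to reach $\CR_*$ from an arbitrary configuration, with uniform bounds. This is easy when one of the outermost particles is away from the boundary. We treat this case first and then reduce the general case to it.

\subsection{Doeblin estimate for the reset set}
The next lemma prescribes $N-1$ jumps towards one particle.

\begin{lemma}\label{lem:force}
Let $O\subset D$ be open, $F\subset O$ measurable and $t,\beta>0$. Let $\Gamma$ be the event that $B$ stays in $O$ during $[0,t]$ and $B_t\in F$. If $\P_{x_1}(\Gamma)\geq\beta$ and $\P_{x_i}(\tau\leq t)\geq\beta$ for all $i\geq2$, then
\[
\P^D_x\bigl(t<T_\infty,\ X_t\in F^N\bigr)\geq\frac\beta2\Bigl(\frac{\beta^2}{2n^2}\Bigr)^{n}.
\]
\end{lemma}
\begin{proof}
Let $B$ be the motion of particle $1$ up to its first jump, and let $\tau_i$ be the first exit time of particle $i$. We consider the following event. The path $B$ realizes $\Gamma$. For each $i\geq2$, we have $\tau_i\leq t$, the first target of particle $i$ is particle $1$, and its new motion stays in $O$ during $[\tau_i,t]$ and ends in $F$. On this event, there are exactly $n$ jumps up to time $t$, and $X_t\in F^N$.

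The times $\tau_i$ and the targets are independent of each other and of $B$. The requirements on them have probability at least $(\beta/n)^n$. Let $Z_v:=\P(\Gamma\mid B_{v'},v'\leq v)$. Given that $\tau_i=v_i$, the remaining requirements have probability $\E[\mathbf 1_\Gamma\prod_{i\geq2}Z_{v_i}]$. For $\eta>0$, we have
\[
\P(\Gamma,\ Z_v<\eta)=\E[Z_v;\,Z_v<\eta]\leq\eta .
\]
The expectation is therefore at least $\eta^n(\beta-n\eta)$, and we take $\eta=\beta/(2n)$.
\end{proof}

We call \emph{level} of $x\in D^N$ the least $k\geq-1$ such that $L_k$ contains a particle. Let $\CS$ be the set of configurations which have a particle in $L_k\cap D_0$, where $k$ is their level.

\begin{proposition}\label{prop:doeblin}
There is $\beta_D>0$ such that $\P^D_x(T_\infty\leq2)\geq\beta_D$ for all $x\in\CS$.
\end{proposition}
\begin{proof}
After relabeling, $x_1\in D_0$ and $|x_i|\leq2d\,|x_1|$ for all $i$. If the level is not $-1$, we even have $|x_i|\leq2\sqrt d\,|x_1|$. We show that at some time $t\leq1$, the process is in $\CR_*$ with a probability bounded below. Corollary~\ref{cor:chain} and the Markov property then conclude.

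\textbf{Case $|x_1|\leq r_{k_2}$,} where $k_2$ is a large fixed integer. Choose $k\geq k_2$ with $r_{k+1}\leq|x_1|\leq r_k$. Each other particle satisfies $r_{j+1}\leq|x_i|\leq r_j$ for some $j$ with $r_j\leq4\sqrt d\,r_k$. If $k_2$ is large, then $j\geq k_1$, and point (2) of proposition~\ref{prop:holes} gives $\P_{x_i}(\tau\leq t_k')\geq\alpha$. By point (3), lemma~\ref{lem:force} applies with
\[
t=t_k',\qquad\beta=\alpha,\qquad O=\{y\in D:|y-x_1|<r_k^{6.95}\},\qquad F=O\cap D_0 .
\]
For $k_2$ large enough, $F^N\subset\CR_*$ and $t_k'\leq1$.

\textbf{Case $|x_1|\geq r_{k_2}$.} Now $x_1$ lies in a fixed compact subset of $D$. Fix a small open ball $F\subset D_0$ with $F^N\subset\CR_*$. The function $y\mapsto\P_y(\tau>1,B_1\in F)$ is continuous and positive on the connected set $D$, so it is bounded below on this compact set. As $D$ is bounded, $\inf_{y\in D}\P_y(\tau\leq1)>0$. Lemma~\ref{lem:force} applies with $t=1$ and $O=D$.
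\end{proof}

\subsection{Extinction of $X$}
Let $\sigma_\CS$ be the entrance time of $X$ in $\CS$.

\begin{lemma}\label{lem:return}
For all $x\in D^N$, one has $\E^D_x(\sigma_\CS\wedge T_\infty)\leq5N$.
\end{lemma}
\begin{proof}
Let $x\notin\CS$ have level $k$. Let $\sigma$ be the first time at which either a particle is in $L_k\cap D_0$, or $L_k$ contains no particle. The inner and outer faces of $L_k$ lie in $D_0$, so the level equals $k$ before $\sigma$. If $\sigma<T_\infty$, then either $X_\sigma\in\CS$, or a jump at time $\sigma$ has increased the level.

Before $\sigma$, each particle of $L_k$ is in a core, or in $\{2d-1<|y|<2d\}$ if $k=-1$. On each of these sets, let $\psi$ be the squared distance to the sphere of $\partial D$ that it borders. Set $\psi:=0$ on $\{\|y\|_\infty<r_{k+1}\}$. No particle passes from one of these sets to another without jumping.

In a core, $\frac12\Delta\psi\geq1$. Near the outer sphere, $\frac12\Delta\psi\geq1-\frac{d-1}{2d-1}\geq\frac12$. A particle jumps only from a point where $\psi=0$, so the jumps of $\sum_i\psi(X^i_t)$ are nonnegative. At least one particle is in $L_k$ before $\sigma$, and $0\leq\psi\leq\min(1,r_k^2)$. It\^o's formula up to $\sigma\wedge T_l\wedge t$, followed by $l,t\to\infty$, gives
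\[
\E^D_x(\sigma\wedge T_\infty)\leq2N\min(1,r_k^2).
\]
We restart at $\sigma$ as long as $\CS$ has not been reached. Each level occurs at most once, and infinitely many changes of level require infinitely many jumps. Summing over $k\geq-1$ gives the bound $2N(1+\frac43)\leq5N$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{th:main}]
By lemma~\ref{lem:return} and Markov's inequality, $\sigma_\CS\wedge T_\infty\leq10N$ with probability at least $\frac12$. With the strong Markov property and proposition~\ref{prop:doeblin}, we obtain
\[
\inf_{x\in D^N}\P^D_x(T_\infty\leq10N+2)\geq\beta_D/2 .
\]
The Markov property then gives $\P^D_x\bigl(T_\infty>j(10N+2)\bigr)\leq(1-\beta_D/2)^j$ for all integers $j\geq1$.
\end{proof}

\section{Applications}\label{s:applications}
Theorem~\ref{th:main} completes the list of the cases in which no assumption on the boundary is needed.

\begin{corollary}
Let $d\geq1$ and $N\geq2$. The system of $N$ particles is almost surely defined for all times in every bounded domain of $\R^d$ if and only if $N=2$ or $d=1$.
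\end{corollary}
\begin{proof}
Two Brownian particles never become extinct in a bounded domain \cite{Kwa24}. A bounded domain of $\R$ is an interval, where there is no extinction for any $N$ \cite{GK12}. Theorem~\ref{th:main} covers the other cases.
\end{proof}

In particular, the statement of \cite[theorem~1.1]{BHM00} is false for every $N\geq3$ and $d\geq2$, even for domains with a single irregular boundary point in the sense of smoothness.

\appendix
\section{Small holes}
Let $W\geq0$ be smooth with compact support. We consider a sequence of finite families of closed cubes. In each family, the cubes have disjoint interiors and cover the support of $W$. All the cubes lie in a fixed bounded set, and the largest side $a$ tends to $0$ along the sequence. All limits and $o(1)$ terms refer to this sequence.

Let $K$ be the union of the holes for $W$, and $\cC$ the union of the cores. In this appendix, $\tau$ is the hitting time of $K$, and $\zeta$ is the killing time at rate $W$. We write $P^W_tf(y):=\E_y[f(B_t);\zeta>t]$. Since $\cC$ has volume $O(a)$,
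\begin{equation}\label{eq:cores}
\forall\eta>0,\qquad\sup_{y\in\R^d,\ t\geq\eta}\P_y(B_t\in\cC)\to0 .
\end{equation}

\begin{lemma}\label{lem:single}
There are functions $w$ on $\R^d\setminus K$, with $-o(1)\leq w\leq1+o(1)$ and $w\to1$ uniformly outside $\cC$, such that for all $t>0$ and $f\in C_b^\infty(\R^d)$,
\begin{equation}\label{eq:semigroup}
\sup_{y\notin K}\bigl|\E_y[f(B_t);\tau>t]-w(y)P^W_tf(y)\bigr|\to0 .
\end{equation}
Moreover, if the starting points lie outside $\cC$ and converge to $y$, then
\begin{equation}\label{eq:single}
(B,\tau)\text{ converges in law to }(B,\zeta)\text{ under }\P_y,\quad\text{in }C(\R_+,\R^d)\times[0,\infty].
\end{equation}
\end{lemma}
\begin{proof}
\textbf{Step 1.} We define
\[
w:=1-\sum_Q\mu_QG(\cdot-z_Q)+G*W,
\]
so that $\frac12\Delta w=-W$ outside $K$. We claim that, uniformly in $Q$ and $y\in Q$,
\begin{equation}\label{eq:w}
w(y)=1-\mu_QG(y-z_Q)+o(1),\qquad\nabla w(y)=-\mu_Q\nabla G(y-z_Q)+o(1),
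\end{equation}
and that $w-1$ and $\nabla w$ are $o(1)$ outside the cubes.

To see this, fix a small $\eta>a$. The cubes at distance more than $\eta$ from $y$ contribute $O_\eta(a)$ to $w-1$ and $\nabla w$, by the mean value theorem. If $y$ is not interior to a cube $Q'$, then $|y-z|\leq(1+\sqrt d)|y-z_{Q'}|$ for all $z\in Q'$. Hence the remaining terms, apart from the pole displayed in \eqref{eq:w}, are bounded by
\[
C\int_{|y-z|\leq C\eta}|y-z|^{1-d}\,dz=O(\eta).
\]
This proves the claim.

It follows that $w=o(1)$ on $\partial K$, and $-o(1)\leq w\leq1+o(1)$ outside $K$. In $Q$ and outside its core, $\mu_QG(y-z_Q)=O(a)$ and $\mu_Q|\nabla G(y-z_Q)|=O(a^{1/d})$. Thus $w\to1$ and $\nabla w\to0$ uniformly outside $\cC$.

\textbf{Step 2.} The function $\chi(v,y):=P^W_{t-v}f(y)$ has bounded derivatives and solves $\partial_v\chi+\frac12\Delta\chi=W\chi$. It\^o's formula gives
\[
\E_y\bigl[w(B_{t\wedge\tau})\,\chi(t\wedge\tau,B_{t\wedge\tau})\bigr]-w(y)P^W_tf(y)=\E_y\int_0^{t\wedge\tau}\bigl((w-1)W\chi+\nabla w\cdot\nabla\chi\bigr)(v,B_v)\,dv .
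\]
It\^o's formula for $w^2$ shows that $\E_y\int_0^{t\wedge\tau}|\nabla w|^2(B_v)\,dv$ is bounded uniformly. By \eqref{eq:cores}, the expected time spent in $\cC$ before time $t$ tends to $0$, uniformly in $y$. By step 1 and the Cauchy--Schwarz inequality, the right hand side thus tends to $0$ uniformly. By step 1 and \eqref{eq:cores}, the first expectation on the left is $\E_y[f(B_t);\tau>t]+o(1)$. This proves \eqref{eq:semigroup}.

\textbf{Step 3.} We apply \eqref{eq:semigroup} successively at finitely many times, using \eqref{eq:cores} to discard the visits to $\cC$ at these times. For $f_j\in C_b^\infty$ and any positive times $v_j$ and $t$, this gives
\[
\sup_{y\notin\cC}\Bigl|\E_y\Bigl[\prod_jf_j(B_{v_j});\tau>t\Bigr]-\E_y\Bigl[\prod_jf_j(B_{v_j});\zeta>t\Bigr]\Bigr|\to0 .
\]
The second expectation is continuous in $y$. The pairs $(B,\tau)$ are tight, and these expectations determine their limit points. This proves \eqref{eq:single}.
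\end{proof}

\begin{lemma}\label{lem:system}
Let $t>0$. Start the particle system in $\R^d\setminus K$ from configurations which converge to $x$ and whose coordinates lie outside $\cC$. Then $T_\infty>t$ with probability tending to $1$, and $X$ converges in law to $\P^W_x$ for the Skorokhod topology on $[0,t]$. Moreover, the probability that some particle is in $\cC$ at time $t$ tends to $0$.
\end{lemma}
\begin{proof}
Up to the first jump, the particles are independent. By \eqref{eq:single}, their driving motions and exit times $\tau_1,\dots,\tau_N$ converge jointly. The limiting times are positive, and distinct when they are finite. Hence the driving motions, the first jump time, the jumping particle and its target converge jointly to their counterparts under $\P^W_x$. Here and below, the labels are disregarded when the limiting time is infinite.

Just after a first jump by particle $i$, every particle is at a point $B^j_{\tau_i}$ with $j\neq i$, and $B^j$ is independent of $\tau_i$. For $\eta>0$, \eqref{eq:cores} gives
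\[
\P(\tau_i<\infty,\ B^j_{\tau_i}\in\cC)\leq\P(\tau_i<\eta)+o(1).
\]
Letting $\eta\to0$, we see that the new configuration has its coordinates outside $\cC$ with probability tending to $1$. The first paragraph holds along any convergent sequence of such configurations. By the strong Markov property and induction on $l$, the driving motions and the first $l$ jumps therefore converge jointly, for every $l$.

The rate $W$ is bounded, so $\P^W_x(T_l\leq t)\to0$ as $l\to\infty$, and almost surely no jump occurs at time $t$. A trajectory with finitely many jumps, at distinct times in $(0,t)$, depends continuously on its starting point, its driving motions and its jumps. This proves the first two claims.

Finally, a jump occurs in $[t-\eta,t]$ with probability at most $C\eta+o(1)$. In the absence of such a jump, $X^i_t=X^i_{t-\eta}+B^i_t-B^i_{t-\eta}$, and this point lies in $\cC$ with probability $o(1)$ by \eqref{eq:cores}. We conclude by letting $\eta\to0$.
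\end{proof}

\begin{thebibliography}{BHIM96}

\bibitem[BBF12]{BBF12} M.~Bieniek, K.~Burdzy and S.~Finch, Non-extinction of a Fleming--Viot particle model, \emph{Probab. Theory Related Fields} 153 (2012).

\bibitem[BBP12]{BBP12} M.~Bieniek, K.~Burdzy and S.~Pal, Extinction of Fleming--Viot-type particle systems with strong drift, \emph{Electron. J. Probab.} 17 (2012).

\bibitem[Bur]{Bur} K.~Burdzy, \emph{My favorite open problems}, list on the author's web page, University of Washington.

\bibitem[BHIM96]{BHIM96} K.~Burdzy, R.~Ho{\l}yst, D.~Ingerman and P.~March, Configurational transition in a Fleming--Viot-type model and probabilistic interpretation of Laplacian eigenfunctions, \emph{J. Phys. A} 29 (1996).

\bibitem[BHM00]{BHM00} K.~Burdzy, R.~Ho{\l}yst and P.~March, A Fleming--Viot particle representation of the Dirichlet Laplacian, \emph{Comm. Math. Phys.} 214 (2000).

\bibitem[CM82]{CM82} D.~Cioranescu and F.~Murat, Un terme \'etrange venu d'ailleurs, in \emph{Nonlinear partial differential equations and their applications, Coll\`ege de France Seminar II}, Pitman (1982).

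\bibitem[GK12]{GK12} I.~Grigorescu and M.~Kang, Immortal particle for a catalytic branching process, \emph{Probab. Theory Related Fields} 153 (2012).

\bibitem[Kac74]{Kac74} M.~Kac, Probabilistic methods in some problems of scattering theory, \emph{Rocky Mountain J. Math.} 4 (1974).

\bibitem[Kin76]{Kin76} J.~F.~C.~Kingman, Coherent random walks arising in some genetical models, \emph{Proc. Roy. Soc. London A} 351 (1976).

\bibitem[Kwa24]{Kwa24} M.~Kwa\'snicki, Fleming--Viot couples live forever, \emph{Probab. Theory Related Fields} 188 (2024).

\bibitem[L\"ob09]{Lob09} J.-U.~L\"obus, A stationary Fleming--Viot type Brownian particle system, \emph{Math. Z.} 263 (2009).

\bibitem[Mor75]{Mor75} P.~A.~P.~Moran, Wandering distributions and the electrophoretic profile, \emph{Theoret. Population Biol.} 8 (1975).

\bibitem[PSV77]{PSV77} G.~C.~Papanicolaou, D.~W.~Stroock and S.~R.~S.~Varadhan, Martingale approach to some limit theorems, in \emph{Papers from the Duke Turbulence Conference}, Duke Univ. Math. Ser. III (1977).

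\bibitem[PV80]{PV80} G.~C.~Papanicolaou and S.~R.~S.~Varadhan, Diffusion in regions with many small holes, in \emph{Stochastic differential systems}, Lecture Notes in Control and Inform. Sci. 25, Springer (1980).

\bibitem[RT75]{RT75} J.~Rauch and M.~Taylor, Potential and scattering theory on wildly perturbed domains, \emph{J. Funct. Anal.} 18 (1975).

\bibitem[Rei02]{Rei02} P.~Reimann, Brownian motors: noisy transport far from equilibrium, \emph{Phys. Rep.} 361 (2002).

\bibitem[Vel25]{Vel25} R.~Veltz, Analysis of a mean-field limit of interacting two-dimensional nonlinear integrate-and-fire neurons, arXiv:2508.19134 (2025).

\bibitem[Vil14]{Vil14} D.~Villemonais, General approximation method for the distribution of Markov processes conditioned not to be killed, \emph{ESAIM Probab. Stat.} 18 (2014).

\end{thebibliography}

\end{document}
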